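\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{rmk}[defn]{Remark}
\theoremstyle{plain}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{cor}[defn]{Corollary}
\numberwithin{equation}{section}

\def\A{\mathbb{A}}
\def\C{\mathbb{C}}
\def\P{\mathbb{P}}
\def\cA{\mathcal{A}}
\def\cC{\mathcal{C}}
\def\cE{\mathcal{E}}
\def\cG{\mathcal{G}}
\def\cH{\mathcal{H}}
\def\cL{\mathcal{L}}
\def\cM{\mathcal{M}}
\def\cN{\mathcal{N}}
\def\cO{\mathcal{O}}
\def\cV{\mathcal{V}}
\def\fm{\mathfrak{m}}
\def\tR{\widetilde{R}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\colength}{colength}

\begin{document}

\title{Irreducibility for space curves with general plane section}
\author{Claude}
\date{Autonomous unpublished manuscript}

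\begin{abstract}
We prove an analogue in $\P^3$ of the irreducibility of the Severi varieties. If $2g\le d^{3/2}-3d$, the Hilbert scheme of smooth connected space curves of degree $d$ and genus $g$ has exactly one irreducible component whose curves meet a plane in $d$ general points. Equivalently, the curves with $H^1(N_C(-1))=0$ form an irreducible family. Such curves exist precisely up to a genus asymptotic to $\frac{2\sqrt2}{3}d^{3/2}$, so the exponent is optimal. In earlier irreducibility theorems of this kind the genus is at most linear in the degree.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\cH_{d,g}$ be the Hilbert scheme of smooth connected curves of degree $d$ and genus $g$ in $\P^3$. The first step in classifying space curves is to find its irreducible components, and those of its compactifications. For particular $(d,g)$ this can be done by wall-crossing, as in Rezaee's study of stable pairs and ideal sheaves in the class of a canonical curve of genus four \cite{Rez}. Little is known uniformly in $d$ and $g$.

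In the plane, Harris \cite{Har} proved Severi's assertion that the irreducible nodal curves of given degree and geometric genus form one family. In space, Ein \cite{Ein} proved that $\cH_{d,g}$ is irreducible for $g\le d-3$. Apart from a few small cases this has been extended to $g\le d$ (see \cite{KK,KKL}), and Guffroy \cite{Guf} treated $g\le 2d-9$ for $d\le 11$. For larger genus, curves on surfaces of low degree produce many components. One can then ask whether there is still a single component of curves that behave generically. Components with good properties have been constructed for genus up to the order $d^{3/2}$ by smoothing and by liaison, for example in \cite{EH,Per,Par,BEF}. These constructions do not give uniqueness. Indeed, generically smooth components with the expected dimension and number of moduli need not be unique \cite{Par}.

We show that a classical condition, studied in \cite{EH,Per,Lar}, does single out one component. Put
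$$\cG_{d,g}=\{C\in\cH_{d,g} : H^1(N_C(-1))=0\}.$$
This is a smooth open subset of pure dimension $4d$. A component of $\cH_{d,g}$ meets it if and only if its curves pass through $d$ general points of a plane. By Larson \cite{Lar}, the Brill--Noether component always has this property, with the sole exception of canonical curves of genus four. Our main result is the following.

\begin{thm}[See Theorem \ref{main1}]\label{main}
Suppose that $0\le 2g\le d^{3/2}-3d$. Then $\cG_{d,g}$ is non-empty and irreducible. In other words, exactly one irreducible component of $\cH_{d,g}$ has curves through $d$ general points of a plane.
\end{thm}

In this range, therefore, all curves with $H^0(N_C(-2))=0$ lie in one component, however they were constructed. The genus can be far larger than the number $4d$ of parameters, so we cannot degenerate to nodal rational curves as in the plane. The next statement shows how much of the possible range is covered. Set
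$$G(d)=\sum_{j\ge1}\max\Bigl\{0,\ d-\binom{j+2}{2}\Bigr\}\sim\frac{2\sqrt2}{3}\,d^{3/2}.$$

\begin{thm}[See Theorem \ref{exist1}]\label{exist}
The space $\cG_{d,g}$ is non-empty if and only if $0\le g\le G(d)$.
\end{thm}

Thus Theorem \ref{main} covers asymptotically more than half of the genera for which the question arises. We expect it to hold for all $g\le G(d)$, but we do not prove this. The bound on $g$ enters only in Section \ref{divisor}. Consequences for enumerative monodromy and for stable pairs are given in Section \ref{hilbert}.

\subsection*{Strategy of the proof}
We use induction on $g$. The curves with a fixed plane section form an affine cone, on which equations of positive weight always have solutions. A dimension count controls the singularities that appear (Sections \ref{counting} and \ref{moduli}). In Section \ref{lowering} we show that every component in genus $g$ arises by gluing two points with the same image on a curve of genus $g-1$. It remains to show that such pairs of points form an irreducible family. We call the components of this family \emph{colours}.

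The main point is in Section \ref{triple}. A connectedness theorem forces the three pairs at a triple point to have the same colour. By making two nodes collide, we deduce that two nodes on one curve have the same colour. In Section \ref{divisor}, the double point formula shows that the divisor of nodal curves is connected in codimension one. Hence there is only one colour.

Several of the tools have well-known sources. The dimension count follows Arbarello and Cornalba \cite{AC}, and the cone is related to Pinkham's deformations of negative weight \cite{Pin}. Forcing a degeneration by collecting branch points is an idea of Diaz \cite{Dia}, and lowering the genus is Harris's strategy. Our use of connectedness is in the spirit of Fulton and Hansen \cite{FH}. Complete families of space curves were studied numerically by Chang and Ran \cite{CR}.

\subsection*{Notation}
\begin{center}
\begin{tabular}{rl}
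$H$: & a fixed plane; $\A^3=\P^3\setminus H$ has coordinates $t,x,y$\\
$U$: & an affine open set of unordered $d$-tuples of points of $H$\\
$\cA$: & the variety of curves $\Gamma$ of degree $d$ with $\Gamma\cap H\in U$\\
$m,\ r,\ \delta$: & multiplicity, number of branches and $\delta$-invariant of a curve germ\\
$\cM_g$, $\cM_g^{(2)}$: & spaces of maps, and of maps with a contracted pair (Section \ref{moduli})\\
$\overline Z$: & the cone attached to a component $Z$ of such a space
\end{tabular}
\end{center}

\subsection*{Conventions}
We work over $\C$. Curves are reduced and of pure dimension one. A variety over $U$ is \emph{dominant} if it is irreducible and dominates $U$. An \emph{arc} is a map from a smooth pointed curve. We often use that a curve germ with $r$ branches has $\delta\ge r-1$.

\section{Counting conditions}\label{counting}

In this section, we bound the dimension of a family of singular curves with general plane section.

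Let $U$ consist of the sets of $d$ points $(1:a_i:b_i)\in H$ with distinct $a_i$. Let $\cA$ be the corresponding open subset of the Chow variety of curves of degree $d$. Its members are reduced and transverse to $H$. On each of them $t$ defines a finite map of degree $d$ to $\P^1$, unramified over $\infty$. Write $(x_i(t),y_i(t))$ for the sheets of this map. Then $\cA$ is an affine variety, whose coordinates over $U$ are the coefficients of the polynomial
$$\Phi=\prod_{i=1}^d\bigl(w-\lambda x_i(t)-\mu y_i(t)\bigr)\in\C[t,\lambda,\mu,w].$$

Let $\Gamma\in\cA$, with normalization $f\colon C\to\P^3$ and normal sheaf $N_f=f^*T_{\P^3}/T_C$. For $o\in\Gamma$, let $\fm$ be the maximal ideal of the analytic local ring, and $\tR$ the normalization of that ring. Let $\cN_\Gamma\subset f_*(N_f/\text{torsion})$ be the image of the sections of $f^*T_{\P^3}$ whose coordinates lie in $\C+\fm\tR$ at every point. We call $\Gamma$ \emph{free} if $H^1(\cN_\Gamma(-1))=0$. For a smooth curve, $\cN_\Gamma$ is the normal bundle.

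\begin{lem}\label{count}
Let $B\subset\cA$ be dominant, and $\Gamma$ its general member. Then $\Gamma$ is free, and
$$4d-\dim B\ \ge\sum_{o\in\operatorname{Sing}\Gamma}(3m_o-r_o-3).$$
The term of $o$ can be increased in either one of the following ways.
\begin{enumerate}
\item[(a)] If some of the branches at $o$ form a germ of multiplicity $2$ with $\delta$-invariant $\delta'$, add $2(\delta'-1)$.
\item[(b)] If some of the branches at $o$ form a germ of multiplicity $3$ with $\delta>2$, add $1$.
\end{enumerate}
\end{lem}

\begin{proof}
We shrink $B$ and pass to an \'etale cover. We may then assume that $B\to U$ is smooth and that the curves have a simultaneous normalization. We may also assume that the singular points and the ramification points of $t$ are given by sections, and that all the discrete invariants below are constant.

Differentiate $x(t),y(t)$ along a tangent vector of $B$, keeping $t$ fixed. This gives a rational section of $\cV=\cO_C(1)^{\oplus2}$, which determines the derivative of $\Phi$ and hence the tangent vector. The section is regular over $t=\infty$, where its value is the induced tangent vector of $U$. Let $\cE$ be the $\cO_{\P^1}$-module generated by these rational sections of $t_*\cV$. It is a globally generated vector bundle, and it equals $t_*\cV$ near $\infty$ by Nakayama's lemma. Therefore
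$$H^1(\cE(-1))=0,\qquad \dim B\le\chi(\cE).$$

Let $o$ be a singular point, or a point where $t$ ramifies. Along $B$, choose a coordinate $z$ on each branch at $o$ so that $u=t-t(o)$ is a power of $z$. Let $\rho_o$ be the degree of the ramification divisor of $t$ over $o$. The functions $x,y$ lie in $\C+\fm\tR$, which is now a fixed space of power series. If a dot denotes differentiation at fixed $z$, our sections have the form
$$(\dot x,\dot y)-\dot t(o)\,\tau,\qquad \tau=(dx/dt,\ dy/dt).$$
As sections of the normal sheaf they are the images of $(\dot t(o),\dot x,\dot y)$. So $\cE\subset t_*\cN_\Gamma$ with finite colength, and $\Gamma$ is free.

Let $M_o\subset\tR^{\oplus2}$ be a $\C\{u\}$-submodule containing all the $(\dot x,\dot y)$. If $t(o)$ is constant on $B$, our sections lie in $M_o$, and we may put $\epsilon_o=0$. If $u\tau\in M_o$, they lie in the module $M_o+\C\tau$, and we may put $\epsilon_o=1$. Riemann--Hurwitz gives $\chi(\cV)=4d-\sum\rho_o$. Hence
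\begin{equation}\label{basic}
4d-\dim B\ \ge\ \sum_o\bigl(\rho_o+\colength M_o-\epsilon_o\bigr).
\end{equation}
We can always take $M_o=(\C+\fm\tR)^{\oplus2}$. It contains $u\tau$ and has colength $2(m_o-1)$. Smooth ramification points contribute non-negative terms, and $\rho_o\ge m_o-r_o$. This proves the first inequality.

For (a) and (b) we choose the affine coordinates generally, so that $\fm\tR=u\tR$ at each singular point. Let $\tR'$ be the normalization of the chosen branches.

In (a), the local ring of these branches is $\C\{u\}+u^{\delta'}\tR'$. It has colength $\delta'-1$ in $\C+u\tR'$ and is stable under $u\,d/du$. We shrink $M_o$ by requiring both coordinates to restrict into this ring.

In (b), the classes of $x-x(o)$ and $y-y(o)$ in the two-dimensional space $u\tR'/(\C u+u^2\tR')$ form a $2\times2$ matrix. If it were invertible, the local ring of the branches would be $\C+u\tR'$, which has $\delta=2$. So it has constant rank at most one along $B$. The same recipe maps $M_o/uM_o$ onto the space of $2\times2$ matrices. We replace $M_o$ by the preimage of the tangent space to the locus of matrices of that rank. This proper submodule contains all the $(\dot x,\dot y)$. It also contains $u\tau$, because $u\,d/du$ acts linearly on the two-dimensional space.
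\end{proof}

We also need a version relative to the fixed plane $\Pi=\{t=0\}$.

\begin{lem}\label{plane}
Let $B\subset\cA$ be dominant, and suppose that its general member $\Gamma$ meets $\Pi$ in $n$ distinct points. Then $4d-\dim B\ge d-n$. If equality holds, $\Gamma$ is smooth. If $4d-\dim B=d-n+1$, then $\Gamma$ is smooth or has a single node.
\end{lem}

\begin{proof}
Use \eqref{basic} with $\epsilon_o=0$ for $o\in\Pi$. Let $d_o=\rho_o+r_o$ be the intersection multiplicity with $\Pi$. The term of $o$ is
$$(d_o-1)+(2m_o-r_o-1).$$
The first summands add up to $d-n$. The second is $0$ at a smooth point, $1$ for two smooth branches, and at least $2$ otherwise.

Suppose that two smooth branches are tangent. If both are transverse to $\Pi$, the proof of (a) increases the term. Otherwise both are tangent to $\Pi$. The coefficients of $z$ in $x,y$ on the two branches then form a matrix of rank one. These coefficients vanish on $uM_o$, so we can shrink $M_o$ as in (b), and again the term increases.

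A singular point outside $\Pi$ contributes at least $\rho_o+2m_o-3\ge1$. Equality requires two smooth branches transverse to the plane $t=t(o)$. By (a), the point then contributes only $1$ only if it is a node.
\end{proof}

By Lemma \ref{count} and Noetherian induction, the curves which are not free lie over a proper closed subset of $U$. \emph{From now on we replace $U$ by a smaller affine open set, so that all members of $\cA$ are free.}

\section{Moduli spaces and their cones}\label{moduli}

Let $\cM_g$ be the space of stable maps $f\colon C\to\P^3$ of degree $d$ and genus $g$ which contract no component and whose image cycle belongs to $\cA$. Such a map is birational onto its image and has no non-trivial automorphisms. We use three spaces of maps with marked smooth points of $C$:
\begin{itemize}
\item $\cM_g^{(2)}$ consists of the $(f,p,q)$ such that $f$ contracts the divisor $p+q$ to a point. We allow $p=q$, in which case the condition is $df_p=0$.
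\item $\cM_g^{(3)}$ consists of the $(f,p,q,s)$ with $(f,p,q)\in\cM_g^{(2)}$, $s\ne p,q$ and $f(s)=f(p)$.
\item $\cM_g^{(2,2)}$ consists of maps with two disjoint contracted pairs.
\end{itemize}

\begin{lem}\label{smooth}
The spaces $\cM_g$, $\cM_g^{(2)}$, $\cM_g^{(2,2)}$ and $\cM_g^{(3)}$ are smooth over $U$, of pure dimensions $4d$, $4d-1$, $4d-2$ and $4d-3$. Their defining equations are transversal. On each fibre over $U$, the smoothing parameters of the nodes of $C$ are part of a system of local coordinates. The components of $\cM_g$ correspond bijectively to those of $\cG_{d,g}$.
\end{lem}

\begin{proof}
Consider the deformations of $f$ and of the marked points which preserve the plane section, the nodes of $C$, the coincidences among marked points, and the contraction of the marked divisors. Their obstruction space is $H^1(\mathcal K(-1))$. Here $\mathcal K$ is the sheaf of sections of $f^*T_{\P^3}$ that are constant on each marked divisor, modulo vector fields on $C$ vanishing at the marked points; we view it on the image $\Gamma$. Modulo torsion, $\mathcal K$ contains $\cN_\Gamma$ with finite colength. So the obstruction space is zero, and all these conditions are independent.

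By Lemma \ref{count}, the general point of a component of $\cM_g$ is an embedding of a smooth free curve. Conversely, $H^1(N_C(-1))=0$ implies that the component of $C$ dominates $U$.
\end{proof}

The limits of these maps are described as follows.

\begin{lem}\label{limit}
Let $f_b\colon C_b\to\P^3$ be a family in $\cM_g$ over a punctured arc, with $C_b$ smooth, whose images converge to $\Gamma\in\cA$. It extends to a flat family whose special fibre $C_0$ is a reduced connected curve, with a finite birational map $f_0\colon C_0\to\Gamma$. If $C_0$ is nodal, then $f_0\in\cM_g$.

Let $V\subset f_0^{-1}(o)$, and let $\Gamma_V$ be the union of the corresponding branches at $o$. Let $\delta_V$ be the total $\delta$-invariant of the image of the part of $C_b$ near $V$, for small $b\neq0$. Then
\begin{equation}\label{delta}
\delta(\Gamma_V)\ \ge\ \delta_V+\sum_{v\in V}\delta(C_0,v).
\end{equation}
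\end{lem}

\begin{proof}
Normalize the total space of the images. The special fibre of the resulting normal surface $S$ is generically reduced, hence reduced. The cokernel of the map from the local ring of $\A^3\times\text{arc}$ to $\bigoplus_{v\in V}\cO_{S,v}$ is finite over the arc. Its generic rank is $\delta_V$, and its special fibre has length $\delta(\Gamma_V)-\sum\delta(C_0,v)$.
\end{proof}

The dilations of $\A^3$ act on all our spaces and act trivially on $U$. They make $\C[\cA]$ a non-negatively graded ring with $\C[U]$ in degree zero.

\begin{defn}
A \emph{cone} is a variety $W=\Spec R$, where $R$ is a non-negatively graded normal domain and $R_0$ is a finite extension of $\C[U]$.
\end{defn}

Let $Z$ be a component of one of the spaces in Lemma \ref{smooth}. Let $\overline Z$ be the normalization, in the function field of $Z$, of the closure of its image in $\cA$. This is a cone, finite over $\cA$. Since $Z\to\cA$ is quasi-finite, Zariski's main theorem shows that $Z$ is an open subset of $\overline Z$.

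The polynomial $\prod_{i<j}(x_i(t)-x_j(t))^2$ has invertible leading coefficient, so its roots are integral over $\C[\cA]$. These roots include the branch points of $t$ and the values of $t$ at singular points. Moreover $x$ and $y$ are integral over $\C[\cA][t]$. Hence the coordinates of the image of a contracted pair are regular functions of weight one on $\overline Z$.

\begin{lem}\label{cone}
Let $W$ be a cone.
\begin{enumerate}
\item Let $Y\subset W$ be closed, invariant and dominant. The common zero locus on $Y$ of $k$ homogeneous functions of positive weight has a dominant component, which is invariant and of codimension at most $k$ in $Y$.
\item Suppose that the common zero locus on $W$ of $k$ such functions has several dominant components. Then each of them meets another one in a set containing a dominant subvariety of codimension at most $k+1$ in $W$.
\end{enumerate}
\end{lem}

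\begin{proof}
A closed invariant subvariety is dominant exactly when it contains $\Spec R_0=V(R_+)$. So (1) is Krull's theorem. For (2), we use Grothendieck's connectedness theorem \cite[Exp.~XIII, Th\'eor\`eme 2.1]{SGA}: in the spectrum of a complete local domain of dimension $n$, the zero locus of $k$ non-units cannot be disconnected by removing a closed set of dimension less than $n-k-1$. Apply this to the completed local ring of $R$ at $R_+$, which is a domain because $R$ is normal.
\end{proof}

\section{Lowering the genus}\label{lowering}

In this section, we produce nodal curves in every component, with no restriction on $d$ and $g$.

\begin{prop}\label{node}
If $g\ge1$, every component $Z$ of $\cM_g$ contains a map whose domain has a non-separating node.
\end{prop}

\begin{proof}
For a map with smooth domain, let $v(t)=\sum v_it^i$ be the monic polynomial whose roots are the branch points of $t$, with multiplicity. Its degree is $2g-2+2d>d$. By the integrality noted above, $v_0,\dots,v_{d-1}$ are homogeneous functions of positive weight on $\overline Z$. If the domain is smooth and $t^k$ divides $v$, the image meets $\Pi$ in at most $d-k$ points.

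Suppose we have a closed, invariant, dominant $Y_k\subset\overline Z$ of codimension $k$ on which $t^k$ divides $v$, and whose general point is an embedding of a smooth curve. We start from $Y_0=\overline Z$. Necessarily $k<d$. The function $v_k$ does not vanish identically on $Y_k$, by Lemma \ref{plane}. Let $Y_{k+1}$ be a dominant component of its zero locus, and $\Gamma$ the curve at its general point.

The number of points in $\Pi$ cannot increase under specialization, so $\Gamma$ meets $\Pi$ in at most $d-k$ points. By Lemma \ref{plane}, $\Gamma$ is smooth or has a single node. By Lemma \ref{limit}, the general point of $Y_{k+1}$ lies in $Z$. If its domain is smooth, $\Gamma$ meets $\Pi$ in at most $d-k-1$ points. Then $\Gamma$ is smooth by Lemma \ref{plane}, and we continue. The process must stop, so $Z$ contains a dominant family of embedded curves with exactly one node.

If these curves are irreducible we are done. Otherwise they are unions $\Gamma_1\cup\Gamma_2$, where $\Gamma_i$ belongs to a component $Z_i$ of the analogous space in smaller degree. We may assume that $\Gamma_1$ has positive genus. Consider the quadruples $(f_1,p_1,f_2,p_2)$ with $f_i\in Z_i$, with $p_i$ a smooth point, and with $f_1(p_1)=f_2(p_2)\in\A^3$. They form an irreducible variety, because translations act simply transitively on $\A^3$. Gluing $p_1$ to $p_2$ maps the open subset with plane section in $U$ into $Z$. By induction on the degree, $Z_1$ contains maps with a non-separating node. By Lemma \ref{smooth}, such maps can have general plane section. Hence $Z$ also contains a map with a non-separating node.
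\end{proof}

\section{Triple points and pairs of nodes}\label{triple}

In this section, we compare different contracted pairs of the same map. Again $d$ and $g$ are arbitrary.

\begin{defn}
The \emph{colour} of a contracted pair $\{p,q\}$ is the connected component of $\cM_g^{(2)}/\mathfrak S_2$ containing it.
\end{defn}

\begin{prop}\label{three}
Let $p,q,s$ be distinct smooth points with the same image under $f\in\cM_g$. Then the three pairs formed from them have the same colour.
\end{prop}

\begin{proof}
It suffices to show that $\{p,q\}$ has the colour of at least one of the other two pairs. By symmetry each of the three pairs then shares its colour with another, so there is only one colour.

Let $T$ be the component of $\cM_g^{(3)}$ containing $(f,p,q,s)$, and $D$ the component of $\cM_g^{(2)}$ containing $(f,p,q)$. Let $\cC$ be the part of the universal curve over $D$ that maps to $\A^3$; we write $s$ for its variable point. It is smooth and irreducible of dimension $4d$. Let $\overline\cC$ be the normalization of the closure of its image in $\overline D\times\A^3$. This is a cone containing $\cC$ as an open subset. The equation $f(s)=f(p)$ defines a closed subset $F\subset\overline\cC$, which is finite over $\cA$ and is cut out by three functions of weight one.

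The closure of $T$ is a dominant component of $F$. The closure of the section $s=p$ is another. By Lemma \ref{cone}, the closure of $T$ contains a dominant subvariety $T'$ of dimension at least $4d-4$ which lies on a second component of $F$. Take an arc centred at a general point of $T'$, whose other points lie in $T$ and have smooth domain. Let $f_0\colon C_0\to\Gamma$ be its limit, and $o\in\Gamma$ the limit of the triple points. The nearby images have $\delta\ge2$ near $o$.

We claim that $C_0$ is nodal, and smooth over $o$. We have $m_o\ge3$, and the sum in Lemma \ref{count} is at most $4$. So $m_o=3$, and there are two cases.

\smallskip\noindent\emph{Case $r_o=2$.} There is no other singular point, and $\delta(\Gamma,o)\le2$ by Lemma \ref{count}(b). By \eqref{delta}, $C_0$ is smooth.

\smallskip\noindent\emph{Case $r_o=3$.} There is at most one other singular point, a node. By Lemma \ref{count}(a), no two branches at $o$ are tangent, so $\delta(\Gamma,o)\le3$. If $C_0$ were singular over $o$, then by \eqref{delta} the fibre would consist of a node and a smooth point. Apply \eqref{delta} to each of these points separately. The nearby maps are then embeddings near each of them, and cannot have a triple point near $o$. This proves the claim.

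\smallskip
Thus $f_0\in\cM_g$, and the marked points converge to smooth points $p_0,q_0,s_0$. The centre of the arc is therefore $(f_0,p_0,q_0,s_0)\in\cC$. If $s_0\ne p_0,q_0$, then $F$ agrees there with $\cM_g^{(3)}$, which is smooth. This is impossible, since two components of $F$ pass through the point. So $s_0=p_0$, say. The pairs $\{p,q\}$ and $\{s,q\}$ then have the same limit in $\cM_g^{(2)}/\mathfrak S_2$, and hence the same colour.
\end{proof}

\begin{prop}\label{two}
Let $f\in\cM_g$ have smooth domain, and suppose that its image has two nodes. The pairs over these nodes have the same colour.
\end{prop}

\begin{proof}
Let $Y$ be the corresponding component of $\cM_g^{(2,2)}$. The images of the two pairs define maps $o_1,o_2\colon\overline Y\to\A^3$. By Lemma \ref{cone}, the locus $o_1=o_2$ has a dominant component of codimension $c\le3$. Let $b_0$ be a general point of this component. Take an arc centred at $b_0$, whose other points lie in $Y$ and have smooth domain. Let $f_0\colon C_0\to\Gamma$ be its limit, and put $o=o_1(b_0)$. We have $\delta(\Gamma,o)\ge2$, and the sum in Lemma \ref{count} is at most $2+c$.

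\smallskip\noindent\emph{Case $m_o\le3$.} Choose the linear form $t$ generally. A nearby curve meets a level plane of $t$ with total multiplicity $m_o$ near $o$, so it cannot have two distinct singular points there. Hence the single equation $t(o_1)=t(o_2)$ implies $o_1=o_2$ near $b_0$, and $c\le1$.

By Lemma \ref{count}, $o$ is the only singular point. It has $\delta=2$ and consists of two or three smooth branches. By \eqref{delta}, $C_0$ is smooth, and $f_0$ is an immersion. Each limit pair therefore consists of two distinct points over $o$. The two pairs either coincide or have the same colour by Proposition \ref{three}.

\smallskip\noindent\emph{Case $m_o\ge4$.} Lemma \ref{count} forces $c=3$ and $m_o=r_o=4$. There is no other singular point, and any three of the four tangent lines are independent. Thus any two, three or four of the branches have $\delta$ equal to $1$, $2$ or $4$ respectively. By \eqref{delta}, no point of $C_0$ lies on all four branches, and the nearby maps are embeddings near each point of $f_0^{-1}(o)$. In particular each limit pair consists of two distinct points.

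If $f_0^{-1}(o)$ has four points, $C_0$ is smooth. Proposition \ref{three} then shows that all pairs among the four points have the same colour, and we are done. Otherwise $f_0^{-1}(o)$ has two or three points, and the limit pairs have a common point $v$ lying on at most two branches. We show that this contradicts $c=3$.

Choose general affine coordinates centred at $o$, and a small disc $|t|\le\varepsilon$. Let $N$ be a small connected neighbourhood of $b_0$. Let $N^\circ\subset N$ consist of the points of $Y$ with smooth domain. It is dense and connected, because $\overline Y$ is normal. For $b\in N^\circ$, the part of $C_b$ near $o$ is a cover of the disc with four boundary circles, one for each branch of $\Gamma$. The partition of these circles by connected components is independent of $b$. Along the arc it is the partition by the points of $f_0^{-1}(o)$, since the Milnor fibre of a reduced curve germ is connected. Let $A_b$ be the component corresponding to $v$. Its image contains both $o_1(b)$ and $o_2(b)$.

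This image lies on a surface $y=\alpha_b(t)+\beta_b(t)x$ with $\alpha_b,\beta_b$ holomorphic. If $A_b$ has degree one, take $\beta_b=0$. If it has degree two, with sheets $(x_1,y_1)$ and $(x_2,y_2)$, then $(x_1-x_2)^2$ has exactly two zeros in the disc. A connected double cover with two boundary circles has at least two branch points. So the zeros are simple and are the branch points, and $\beta_b=(y_1-y_2)/(x_1-x_2)$ is holomorphic.

The functions $\alpha_b,\beta_b$ are bounded on $|t|=\varepsilon$ uniformly in $b$. Cauchy's estimates give a constant $K$ with
$$|y(o_1)-y(o_2)|\le K\bigl(|t(o_1)-t(o_2)|+|x(o_1)-x(o_2)|\bigr)$$
on $N^\circ$, and hence on $N$. So two equations define $o_1=o_2$ near $b_0$. This gives $c\le2$, a contradiction.
\end{proof}

\section{The divisor of nodal curves}\label{divisor}

In this section, we show that there are enough curves with two nodes to link all the colours.

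\begin{prop}\label{colour}
Suppose that
\begin{equation}\label{range}
4(g-1)^2+10d(g-1)<d^2(d-7).
\end{equation}
Then exactly one colour occurs over each component $Z$ of $\cM_g$.
\end{prop}

\begin{proof}
\emph{Step 1: a complete surface.} Write $\overline Z=\Spec R$, and let $X$ be a general fibre of $\overline Z\to\Spec R_0$. Since $R$ is normal and graded, the fraction field of $R_0$ is algebraically closed in that of $R$. So $X$ is an irreducible normal affine cone of dimension $2d$. Let $\Sigma$ be a general complete intersection surface in its projectivization. It is irreducible and normal.

The curves preserved by a non-trivial dilation about the origin have codimension at least three in $X$. Indeed, translations act on $X$, and no curve is preserved by non-trivial dilations with two different centres. Such a curve would be preserved by their commutator, a translation, and so would be a union of parallel lines. Hence $\C^*$ acts freely over $\Sigma$.

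By Lemma \ref{count}, each point of $\Sigma$ gives a curve that is smooth, or has one or two nodes, or has a single ordinary cusp. Two nodes or a cusp occur at only finitely many points. By Lemma \ref{limit}, every point of $\Sigma$ comes from $Z$, except possibly for cuspidal curves of arithmetic genus $g$. Remove these finitely many points to obtain $\Sigma^\circ$. It is smooth by Lemma \ref{smooth} and Bertini's theorem.

Let $D\subset\Sigma^\circ$ be the reduced curve where the map is not an embedding. Every colour over $Z$ occurs on $D$, because each component of $\cM_g^{(2)}$ over $Z$ maps onto a dominant invariant subset of codimension one. The image curves along $D$ have arithmetic genus greater than $g$. Arithmetic genus cannot decrease when one reduced curve specializes to another, so $D$ is closed in $\Sigma$.

By Proposition \ref{two}, each point of $D$ has a well-defined colour. A limit of contracted pairs along $D$ is again a contracted pair, since the map is an embedding over the image of any node of its domain. So the colour is locally constant on $D$. It remains to show that $D$ is non-empty and connected.

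\smallskip\noindent
\emph{Step 2: the class of $D$.} Let $\cL$ be the line bundle on $\Sigma^\circ$ whose sections are the functions of weight one. Its class $\eta$ has positive degree on every complete curve. The universal map descends to a map from a family of nodal curves over $\Sigma^\circ$ to the projective completion of the vector bundle $\cL^{\oplus3}$. Let $\omega$ be the relative dualizing sheaf, $\kappa$ the pushforward of $\omega^2$, and $\Delta$ the divisor of singular domains. We claim that
\begin{equation}\label{class}
2D=(d^2-7d-6g+6)\,\eta-\kappa+\Delta
\end{equation}
in degree on every complete curve in $\Sigma^\circ$.

Such a curve is a Cartier divisor on $\Sigma$, and so is a difference of very ample divisors. It therefore suffices to treat a general very ample curve $B\subset\Sigma^\circ$. We use $\eta,\kappa,\Delta$ also for the degrees on $B$. Let $S\to\mathbf P$ be the map over $B$, where $\mathbf P$ is a $\P^3$-bundle. By Lemma \ref{smooth} and Bertini's theorem, $S$ is a smooth surface, and the map is an embedding except for $D\cdot B$ transversal double points.

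Let $F$ be the fibre class, $H$ the divisor at infinity, and $\zeta=H+\eta F$. We have
$$c(T_{\mathbf P/B})=(1+\zeta)^3(1+H),\qquad \zeta^3H=0,\qquad \zeta^4=\eta.$$
The plane section is constant along $B$. So $H|_S$ is a sum of $d$ disjoint sections, each with normal bundle $\cL^{-1}$. On $S$ this gives
$$H^2=-d\eta,\qquad \omega H=d\eta,\qquad \zeta H=0,\qquad \zeta^2=d\eta,\qquad \omega\zeta=(d+2g-2)\eta.$$
The image of $S$ has numerical class $d\zeta^2+a\zeta F$ for some $a$. Intersecting with $\zeta H$ gives $a=0$, so its self-intersection is $d^2\eta$. Since $c(T_S)/c(T_B)=1-\omega+\Delta$, the normal bundle $N$ of the map satisfies
$$c_2(N)=3\zeta^2+3\zeta H+(3\zeta+H)\omega+\kappa-\Delta=(7d+6g-6)\eta+\kappa-\Delta.$$
The double point formula \cite[Theorem 9.3]{Ful} says that $2D\cdot B=d^2\eta-c_2(N)$. This is \eqref{class}.

\smallskip\noindent
\emph{Step 3: positivity.} Let $B$ now be the normalization of any complete irreducible curve in $\Sigma^\circ$ whose general member has smooth domain. Then $\Delta\ge0$, and the formulas for $H^2$ and $\omega H$ still hold. The class $(2g-2)H-d\omega$ has degree zero on the fibres. By the Hodge index theorem its square is at most zero, that is,
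$$\kappa\le\Bigl(\frac{4(g-1)^2}{d}+4(g-1)\Bigr)\eta.$$
Together with \eqref{class} and \eqref{range}, this gives
$$2D\cdot B\ \ge\ \Bigl(d^2-7d-10(g-1)-\frac{4(g-1)^2}{d}\Bigr)\eta\ >\ 0.$$
In particular $D$ is non-empty. The inequality applies to each component of $D$, because the general image there has a single node and the domain is its normalization. If $D$ were a disjoint union of two curves, both would have positive self-intersection. This contradicts the Hodge index theorem on a resolution of $\Sigma$. So $D$ is connected.
\end{proof}

\section{The Hilbert scheme and the space of stable pairs}\label{hilbert}

We now prove the theorems of the introduction and record two consequences.

\begin{thm}\label{main1}
Theorem \ref{main} holds.
\end{thm}

\begin{proof}
The hypothesis says that $(2g+3d)^2\le d^3$. It implies \eqref{range} for every genus from $0$ to $g$. By Lemma \ref{smooth}, it suffices to show that $\cM_g$ is non-empty and irreducible. This holds for $g=0$, since smooth rational curves of degree $d$ form an irreducible family and are free.

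Suppose that it holds for $\cM_{g-1}$. By Proposition \ref{colour}, the normal variety $\cM^{(2)}_{g-1}/\mathfrak S_2$ is non-empty and connected, hence irreducible. Pairs of distinct points form a dense open subset of it, by Lemma \ref{count}. Gluing the two points maps this subset to $\cM_g$. The image is irreducible, and it meets every component of $\cM_g$ by Proposition \ref{node}. Since $\cM_g$ is smooth, it has exactly one component.
\end{proof}

\begin{thm}\label{exist1}
Theorem \ref{exist} holds.
\end{thm}

\begin{proof}
A general set of $d$ points in the plane has Hilbert function $h(j)=\min\{d,\binom{j+2}{2}\}$. Castelnuovo's bound $g\le\sum_{j\ge1}(d-h(j))$ therefore gives $g\le G(d)$.

Conversely, the minimal resolution of general points in the plane has no generator and syzygy of the same degree (Gaeta's theorem, see \cite{GM}). All the entries of its Hilbert--Burch matrix have degree one or two. A general matrix with the same degrees on $\P^3$ defines a smooth arithmetically Cohen--Macaulay curve. This curve is connected, has general plane section, and attains Castelnuovo's bound. So $\cM_{G(d)}$ is non-empty. Normalizing the node given by Proposition \ref{node} lowers the genus by one, and we reach every smaller genus.
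\end{proof}

\begin{rmk}
The condition $H^1(N_C(-1))=0$ in Theorem \ref{main} cannot be weakened to $H^1(N_C)=0$. Curves of type $(3,d-3)$ on a smooth quadric have genus $2d-8$ and satisfy $H^1(N_C)=0$. For $d\ge49$ they lie in the range of the theorem and form a second component, whose plane sections lie on conics.
\end{rmk}

\begin{cor}
Let $0\le 2g\le d^{3/2}-3d$, and let $Q$ be a smooth quadric. Only finitely many curves in $\cH_{d,g}$ pass through $2d$ general points of $Q$ without lying on $Q$. If there are any, the monodromy permutes them transitively.
\end{cor}

\begin{proof}
By generic smoothness, $H^0(N_C)\to H^0(N_C|_{C\cap Q})$ is surjective for each such curve. Hence $H^1(N_C(-2))\cong H^1(N_C)$, and Serre duality gives $h^0(N_C(-2))=h^0(N_C(-4))$. Multiplication by quadrics strictly increases the dimension of a non-zero space of sections, so both numbers are zero. The curves with $H^1(N_C(-2))=0$ form an open subset of $\cG_{d,g}$, on which $C\mapsto C\cap Q$ is \'etale wherever it is defined. This subset is irreducible by Theorem \ref{main}.
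\end{proof}

Finally, we return to the two compactifications considered in \cite{Rez}.

\begin{cor}
Let $0\le 2g\le d^{3/2}-3d$ and $i\ge0$.
\begin{enumerate}
\item The space of Pandharipande--Thomas stable pairs \cite{PT} of degree $d$ and Euler characteristic $1-g+i$ has exactly one component whose general member is supported on a smooth connected curve of genus $g$ with general plane section. It has dimension $4d+i$.
\item The Hilbert scheme with polynomial $dt+1-g+i$ has exactly one component whose general member is such a curve together with $i$ distinct isolated points. It has dimension $4d+3i$.
\end{enumerate}
\end{cor}

\begin{proof}
A stable pair with smooth support is a curve with an effective divisor, and having smooth support is an open condition. So the relative $i$-th symmetric product of the universal curve over $\cG_{d,g}$ is open in the space of pairs. Similarly, the disjoint unions of a curve in $\cG_{d,g}$ and $i$ distinct points form an open subset of the Hilbert scheme. Both sets are irreducible by Theorem \ref{main}.
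\end{proof}

\end{document}
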